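\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\OO}{\mathcal O}
\newcommand{\ud}{\overline{\delta}}
\newcommand{\VE}{\varepsilon}
\newcommand{\lm}{\lambda}
\newcommand{\bW}{\mathbf W}
\newcommand{\bV}{\mathbf V}
\newcommand{\bZ}{\mathbf Z}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Pinned spherical configurations]{Pinned spherical configurations and sets of positive upper density in $\R^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be a finite subset of a sphere and let $d\geq|P|$. We prove that every set of positive upper density in $\R^d$ contains isometric copies of all the dilates $\lm P$, $\lm_0\leq\lm\leq\lm_1$, with one vertex in common, where $\lm_0$ does not depend on $\lm_1$. No other finite sets have this property. For $n$-dimensional simplices we obtain the optimal number of pinned copies in dimension $n+1$, as predicted by Huckaba, Lyall and Magyar, and also in dimension $n$ when $n\geq5$. In every dimension $d\geq3$ the method gives a pointwise ergodic theorem for multiple averages over rotations.
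\end{abstract}
\maketitle

\section{Introduction}

We write $B_N=[-N/2,N/2]^d$, and denote the \emph{upper density} of $A\subseteq\R^d$ by
\[\ud(A)=\limsup_{N\to\infty}N^{-d}|A\cap B_N|.\]
The set $A$ is always Borel. Nothing is lost by this, as a measurable set has a Borel subset of the same upper density.

A \emph{configuration} is a set $P=\{0,v_1,\dots,v_n\}\subseteq\R^d$ with $n\geq2$, and $0$ is its \emph{pin}. It is a \emph{simplex} if the $v_j$ are linearly independent, and \emph{spherical} if it lies on a sphere. With $\mu$ the Haar probability measure on $SO(d)$, the copies of $\lm P$ in $A$ that are pinned at $x$ are counted by
\[\mathcal N_\lm(A,x)=\mu\bigl(\{U\in SO(d):x+\lm U(P)\subseteq A\}\bigr).\]

\subsection{Existing results}

A planar set of positive upper density realizes all large distances \cite{FKW}. Bourgain \cite{B1} showed that the distances in $[\lm_0,\lm_1]$ can all be measured from one point. He also showed that if $P$ is a simplex, $d\geq n+1$ and $\ud(A)>0$, then $A$ contains a copy of $\lm P$ for every large $\lm$. Huckaba, Lyall and Magyar combined the two statements, at the cost of a dimension.

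\begin{thm}[Theorem 1.4 in \cite{HLM}]\label{HLMthm}
Let $P$ be a simplex, $d\geq n+2$, $\ud(A)>0$ and $\VE>0$. There is $\lm_0$ such that, for each $\lm_1\geq\lm_0$, some $x\in A$ satisfies $\mathcal N_\lm(A,x)>\ud(A)^n-\VE$ for all $\lm\in[\lm_0,\lm_1]$.
\end{thm}

They expected this to hold for $d=n+1$ as well. One cannot take $\lm_1=\infty$, see \cite{W}. A discrete analogue is proved in \cite{LMNW}, and the associated maximal operators are studied in \cite{CLM,IPP}. Unpinned theorems are also known for products of simplices \cite{LM}, and for spherical configurations over finite fields \cite{LMP,Sun}. We know of no pinned theorem for isometric copies of an affinely dependent configuration.

Graham \cite{Gr}, extending an example from \cite{B1}, showed that $P$ must be spherical for even an unpinned theorem to hold. If it is not, there are $c_0,\dots,c_n$ with $\sum_jc_j|x+\lm Uv_j|^2=\lm^2$ identically, where $v_0=0$. The set of $y$ for which every $c_j|y|^2$ is close to an integer has positive density, and it contains a copy of $\lm P$ only if $\lm^2$ is close to an integer. Thickening the set removes this obstruction. Let $A_\eta$ denote the $\eta$-neighborhood of $A$.

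\begin{thm}[Ziegler \cite{Z}]\label{Zthm}
Let $P$ be any configuration, $d\geq2$ and $\ud(A)>0$. For all large $\lm$ and all $\eta>0$, the set $A_\eta$ contains an isometric copy of $\lm P$.
\end{thm}

\subsection{New results}

Our main result is that Graham's obstruction is the only obstruction to a pinned theorem, once $d\geq|P|$. Moreover, nearly all points of $A$ serve as pins.

\begin{thm}[Pinned Spherical Configurations]\label{T1}
Let $P$ be spherical, $d\geq|P|$ and $\VE>0$. There is $c=c(n,\VE)>0$ with the following property. For every $A\subseteq\R^d$ there is $\lm_0=\lm_0(A,P,\VE)$ such that, for each $\lm_1\geq\lm_0$,
\[\ud\bigl(\{x\in A:\mathcal N_\lm(A,x)\geq c\ \text{ for all }\lm_0\leq\lm\leq\lm_1\}\bigr)\geq\ud(A)-\VE.\]
\end{thm}

For simplices we recover the optimal count of Theorem \ref{HLMthm} in the dimension predicted in \cite{HLM}. When $n\geq5$ we reach $d=n$, the least dimension into which the simplex fits.

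\begin{thm}[Pinned Simplices]\label{T2}
Theorem \ref{HLMthm} holds whenever $d\geq n+1$, and also when $d=n\geq5$.
\end{thm}

Call $P$ \emph{admissible} if $v_1,\dots,v_n$ are pairwise linearly independent. A line meets a sphere at most twice, so spherical configurations are admissible. Part (i) below matches the gaps of order $1/\lm$ in Graham's example, and part (ii) is a pinned form of Theorem \ref{Zthm}.

\begin{thm}[Pinned Non-spherical Configurations]\label{T3}
Let $P$ be admissible and $\ud(A)>0$.
\begin{itemize}
\item[(i)] If $d\geq|P|$, there is $\lm_0$ such that for each $\lm_1\geq\lm_0$ some $x\in A$ has the following property: every interval $[\lm,\lm+\lm_0/\lm]$ with $\lm_0\leq\lm\leq\lm_1$ contains a $t$ with $\mathcal N_t(A,x)>0$.
\item[(ii)] If $d\geq3$ and $\eta>0$, there is $\lm_0$ such that for each $\lm_1\geq\lm_0$ some $x\in A$ satisfies $\mathcal N_\lm(A_\eta,x)>0$ for all $\lm_0\leq\lm\leq\lm_1$.
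\end{itemize}
\end{thm}

The last result is a multiple version of the spherical ergodic theorem of Jones \cite{J}.

\begin{thm}[Pointwise Convergence]\label{T4}
Let $d\geq3$, let $P$ be admissible, and let $T$ be a measurable measure-preserving action of $\R^d$ on a probability space. If $f_j\in L^{p_j}$ and $\sum_j1/p_j<(d-1)/d$, then
\[\int_{SO(d)}f_1(T^{\lm Uv_1}\zeta)\cdots f_n(T^{\lm Uv_n}\zeta)\,d\mu(U)\]
converges as $\lm\to\infty$, for almost every $\zeta$.
\end{thm}

We do not determine the least dimension in Theorem \ref{T1}, and we do not treat the cases $d=n\in\{2,3,4\}$ of Theorem \ref{T2}. The proofs apply equally to upper Banach density.

\subsection{Outline of paper}

For affinely dependent $P$ the count is not controlled by the low frequencies of $1_A$, and we use higher order Fourier analysis. Nilmanifolds entered this subject in \cite{Z}, and Gowers norms in \cite{CMP}. Exact copies are sensitive to arbitrarily fine structure in $A$, so we work in an ultraproduct, which retains that structure.

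Section \ref{reduce} reduces the theorems to three propositions, and Section \ref{prelim} collects some tools. The first proposition, proved in Section \ref{proof1}, splits a function into a structured and a uniform part. The second, proved in Section \ref{proof2}, shows that the uniform part is negligible at all large scales simultaneously. Here we apply Cauchy--Schwarz with the pin and the scale held fixed, until only a linear spherical average is left. The third, proved in Section \ref{proof3}, shows that the structured part converges as $\lm\to\infty$ at almost every pin. This is where sphericity is used. Two lemmas on nilmanifolds are proved in Section \ref{nil}.

\subsection{Further notation}

From now on $d\geq3$ and $P$ is admissible. Constants in $\ll$ and $O(\cdot)$ may depend on $d$, $P$ and fixed auxiliary objects, but not on any scale or on the index $i$ below. We put $e(t)=\exp(2\pi\sqrt{-1}\,t)$, $\Delta_hf(x)=f(x)f(x+h)$ and $(u\otimes\xi)v=(\xi\cdot v)u$. The oscillation $\osc$ of a real function is its supremum minus its infimum.

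A \emph{nilmanifold} $G/\Gamma$ is the quotient of a connected, simply connected nilpotent Lie group by a lattice. A connected closed subgroup $H$ is \emph{rational} if $H\cap\Gamma$ is a lattice in $H$. A \emph{character} of $H$ means a non-zero continuous homomorphism $\chi:H\to\R$ with $\chi(H\cap\Gamma)\subseteq\Z$. A map $g$ into $G$ is \emph{polynomial of degree at most $D$} if $\log g$ is. If $(\mathfrak g_r)_{r\geq1}$ is the lower central series of the Lie algebra $\mathfrak g$, then
\[\mathfrak p_D=\sum_{r\geq1}\mathfrak g_r\otimes\{\text{polynomials on $\R^d$ of degree}\leq rD\}\]
is a finite-dimensional Lie algebra under the pointwise bracket. Thus $\exp\mathfrak p_D$ is a group, and it contains all polynomial maps $\R^d\to G$ of degree at most $D$.

\section{Reducing Theorems \ref{T1}--\ref{T4} to Key Propositions}\label{reduce}

\subsection{Limit functions}

Fix $N_i\to\infty$ and give the tori $X_i=\R^d/N_i\Z^d$ their Haar probability measures. Fix also a non-principal ultrafilter. The symbol $\lim_i$ and the phrase ``for most $i$'' refer to it. Let $X$ be the ultraproduct of the $X_i$, with its Loeb probability measure.

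A \emph{limit function} is a uniformly bounded sequence $f=(f^i)$ of real Borel functions on the $X_i$. It defines a measurable function $f(x)=\lim_if^i(x_i)$ of $x=(x_i)\in X$, with $\int f=\lim_i\int f^i$. Every bounded measurable function on $X$ agrees almost everywhere with a limit function having the same bound, see \cite{Cu}. \emph{Convolutions, averages and suprema are always formed on $X_i$, before the limit in $i$ is taken.} We call $f$ \emph{Lipschitz} if the $f^i$ have a common Lipschitz constant, and \emph{continuous} if
\[\lim_{\tau\to0}\lim_i\sup_{|y|\leq\tau}\|f^i(\cdot+y)-f^i\|_2=0.\]
The \emph{local mean} $\bar f$ is the $L^2(X)$ limit of the averages of $f$ over cubes of side $R\to\infty$, see Section \ref{mean}.

We study the averages
\[\A_\lm(x)=\A_\lm(f_1,\dots,f_n)(x)=\int_{SO(d)}\prod_{j=1}^nf_j(x+\lm Uv_j)\,d\mu(U),\]
and measure any such family by the seminorm
\[\|\A\|_*=\lim_{a\to\infty}\lim_{b\to\infty}\Bigl\|\sup_{a\leq\lm\leq b}|\A_\lm|\Bigr\|_{L^1(X)}.\]
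Stein's spherical maximal theorem \cite{St} gives, for each $j$,
\begin{equation}\label{stein}
\|\A(f_1,\dots,f_n)\|_*\ll\|f_j\|_2\prod_{l\neq j}\sup|f_l|.
\end{equation}

For an interval $I=[\lm,\lm+\tau]$ with $\tau\geq0$, put $\A_I=\int_0^1\A_{\lm+t\tau}\,dt$. Let $\OO_{a,b}(x)$ be the oscillation of $\A_I(x)$ over all $I\subseteq[a,b]$. We say that the averages \emph{converge} if
\begin{equation}\label{conv}
\lim_{a\to\infty}\lim_{b\to\infty}\|\OO_{a,b}\|_1=0.
\end{equation}
In that case $\A_\lm$ has a limit $\A_\infty$ in $L^1(X)$, and $\|\A-\A_\infty\|_*=0$. We say that they \emph{converge along windows} if \eqref{conv} holds when $\OO_{a,b}$ is formed using only the intervals with $\lm\tau\geq a$. In either case the left side of \eqref{conv} is subadditive in $\A$ and at most $2\|\A\|_*$.

\subsection{Key Propositions}

Let $z_1,z_2,\dots$ be independent standard Gaussian vectors in $\R^d$. A limit function $f$ is \emph{uniform} if, for every $k\geq1$,
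\[[f]_{k;L}:=\E\int\Delta_{Lz_1}\cdots\Delta_{Lz_k}f\longrightarrow0\qquad\text{as }L\to\infty.\]
A sequence $\pi=(\pi^i)$ of Borel maps from $X_i$ to a fixed nilmanifold $G/\Gamma$ is \emph{locally polynomial} if there is $D$ with the following property. For almost every $x\in X$ there are $g_i\in\exp\mathfrak p_D$ and $R_i$, with $\lim_iR_i=\infty$, such that
\begin{equation}\label{local}
\pi^i(x_i+y)=g_i(y)\Gamma\qquad(|y|\leq R_i).
\end{equation}
A limit function is \emph{structured} if it equals $F\circ\pi$ for such a $\pi$ and a continuous $F$. Taking products of nilmanifolds shows that finitely many structured functions can be written with the same $\pi$.

\begin{propn}[Dichotomy]\label{P1}
Every limit function with $|f|\leq1$ can be written $f=f_{\rm str}+f_{\rm unf}$, where $f_{\rm unf}$ is uniform, $|f_{\rm str}|\leq1$, and $f_{\rm str}$ is an $L^2$ limit of structured functions bounded by $1$. If $f$ is continuous, so are both parts.
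\end{propn}

\begin{propn}[Uniform Part]\label{P2}
If one of $f_1,\dots,f_n$ is uniform, then $\|\A(f_1,\dots,f_n)\|_*=0$ in each of the following cases:
\begin{itemize}
\item[(a)] $d\geq n+1$;
\item[(b)] $P$ is a simplex and $d=n\geq5$;
\item[(c)] $f_1,\dots,f_n$ are continuous.
\end{itemize}
\end{propn}

\begin{propn}[Structured Part]\label{P3}
If $f_1,\dots,f_n$ are structured, then the averages converge along windows. If $P$ is spherical they converge, and if $P$ is a simplex then $\A_\infty=\bar f_1\cdots\bar f_n$.
\end{propn}

\begin{cor}\label{C}
In each of the cases {\rm(a), (b), (c)}, the conclusions of Proposition \ref{P3} hold without the assumption that the $f_j$ are structured. If the $f_j$ are Lipschitz, then the averages converge.
\end{cor}

\begin{proof}
Decompose each $f_j$ by Proposition \ref{P1} and expand. By Proposition \ref{P2} we may discard every term with a uniform entry. By \eqref{stein}, the remaining term is a $\|\cdot\|_*$-limit of families covered by Proposition \ref{P3}. The formula for $\A_\infty$ persists, because $f\mapsto\bar f$ is an $L^2$ contraction that annihilates uniform functions.

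For Lipschitz functions we have $\A_\lm=\A_{[\lm,\lm+\tau]}+O(\tau)$. For fixed $\tau>0$ and $a$, the condition $\lm\tau\geq a$ holds for all large $\lm$. Convergence along windows therefore implies convergence.
\end{proof}

\subsection{Proof of Theorems \ref{T1}--\ref{T4}}

Given $A$, put $\delta=\ud(A)$ and choose $N_i$ with $N_i^{-d}|A\cap B_{N_i}|\to\delta$. Regard $A_i=A\cap B_{N_i}$ as a subset of $X_i$. For fixed $\lm_1$ and $\eta$, the points within $O(\lm_1+\eta)$ of the boundary form a proportion $o(1)$ of $B_{N_i}$. We may therefore look for pins in $X_i$.

\subsubsection{Proof of Theorems \ref{T1} and \ref{T3}}

Take all the $f_j$ equal to $f$, where $f^i=1_{A_i}$. For Theorem \ref{T3}(ii) take instead the Lipschitz function $f^i=\max\{0,1-\dist(\cdot,A_i)/\eta\}\geq1_{A_i}$. Corollary \ref{C} gives \eqref{conv}, along windows in the case of Theorem \ref{T3}(i).

Let $0<\VE<1$. There are $K$ and $\kappa>0$, depending only on $n$ and $\VE$, such that
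\begin{equation}\label{FK}
\sum_{q=1}^K\int_Z\prod_{j=1}^n1_Z(x+qw_j)\,dx\geq\kappa
\end{equation}
for all $Z\subseteq X_i$ of measure at least $\VE/2$ and all $w_1,\dots,w_n\in\R^d$. This follows by applying the multidimensional Szemer\'edi theorem \cite{FK} to the sets $\{m\in\{1,\dots,K\}^n:x+\sum m_jw_j\in Z\}$ and averaging over $x$.

Put $c=\kappa/(4K)$, and choose $a\geq1$ with $\|\OO_{a,b}\|_1<c\VE/2$ for all $b$. Fix $b\geq2Ka$. The same inequality then holds on $X_i$ for most $i$. For these $i$, the set $Z=\{x\in A_i:\A_{[a,2a]}(x)<2c\}$ has measure less than $\VE/2$. Otherwise, averaging \eqref{FK} over $w_j=\lm Uv_j$ with $a\leq\lm\leq2a$ would give
\[\kappa\leq\sum_{q=1}^K\int_Z\A_{[qa,2qa]}\leq K\Bigl(2c+\int\OO_{a,b}\Bigr)\leq3Kc<\kappa.\]
The set where $\OO_{a,b}>c$ also has measure less than $\VE/2$. At every other point of $A_i$ we have $\A_I\geq c$ for all the intervals $I\subseteq[a,b]$ under consideration. As $b$ is arbitrary, both theorems follow with $\lm_0=a$, where for Theorem \ref{T3} we take $\VE<\delta$.\qed

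\subsubsection{Proof of Theorem \ref{T2}}

With $f^i=1_{A_i}$, Corollary \ref{C} gives $\|\A-\bar f^{\,n}\|_*=0$. By \eqref{meanprop} below, $\int f\bar f\geq\delta\int f$. Hence $\{f=1,\ \bar f\geq\delta\}$ has measure $\kappa>0$. Choose $a$ so that $\|\sup_{a\leq\lm\leq b}|\A_\lm-\bar f^{\,n}|\|_1<\kappa\VE/2$ for all $b$. For each $b$, the supremum is less than $\VE/2$ at some point $x$ of this set. For most $i$, the point $x_i\in A_i$ then satisfies $\A_\lm(x_i)>\delta^n-\VE$ for all $\lm\in[a,b]$. Such $x$ form a set of positive measure, so we can keep $x_i$ away from the boundary.\qed

\subsubsection{Proof of Theorem \ref{T4}}

We may assume that all $p_j$ are finite. Put $1/p=\sum1/p_j$, so that $p>d/(d-1)$. H\"older's inequality on $SO(d)$ and the ergodic form of Stein's theorem \cite{J} bound the $L^p$ norm of the maximal average by $O(\prod\|f_j\|_{p_j})$. By density we may thus assume that the $f_j$ are bounded and uniformly Lipschitz along orbits.

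Let $O_{a,b}(\zeta)$ be the oscillation of the ergodic averages over $\lm\in[a,b]$, and let $O=\lim_a\lim_bO_{a,b}$. Take $N_i=i$, and define Lipschitz limit functions by
\[f_j^i(y)=f_j(T^y\zeta)\min\{1,\dist(y,\partial B_i)\}\qquad(y\in B_i).\]
Let $\mathcal I$ be the invariant $\sigma$-algebra. By Wiener's ergodic theorem, for almost every $\zeta$ we have $\|\OO_{a,b}\|_1=\E(O_{a,b}|\mathcal I)(\zeta)$ for all integers $a\leq b$. Corollary \ref{C} gives $\E(O|\mathcal I)=0$, so $O=0$ almost everywhere.\qed

\section{Preliminaries}\label{prelim}

\subsection{A smooth cutoff and the local mean}\label{mean}

Write $\phi_R(y)=R^{-d}\phi(y/R)$. Fix a radial Schwartz function $\psi$ such that $\widehat\psi$ is non-negative, compactly supported, and equal to $1$ on the unit ball. For a subspace $E$, let $\psi^E_R$ be the kernel on $E$ with Fourier transform $\widehat\psi(R\xi)$, $\xi\in E$.

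Given a limit function $f$, let $\varrho$ be the vague limit of the measures $\sum_\xi|\widehat{f^i}(\xi)|^2\delta_\xi$. If $\phi,\phi'\in L^1$ have integral $1$, then
\[\|f*\phi_R-f*\phi'_{R'}\|_2^2=\int|\widehat\phi(R\xi)-\widehat{\phi'}(R'\xi)|^2\,d\varrho(\xi)\longrightarrow0\]
as $R,R'\to\infty$. So $\bar f=\lim_Rf*\phi_R$ exists in $L^2(X)$ and does not depend on $\phi$. It has the same integral as $f$, and it is non-negative if $f$ is. Taking $\phi$ to be $\psi$ or a Gaussian, we find
\begin{equation}\label{meanprop}
\bar f*\psi_R=\bar f\ \text{ a.e.},\qquad\int f\bar f\geq\Bigl(\int f\Bigr)^2,\qquad\|\bar f\|_2^2=\lim_{L\to\infty}[f]_{1;L}.
\end{equation}

\subsection{Spherical maximal estimates}

Let $\nu$ have a smooth density on the unit sphere of a subspace $E$ with $\dim E\geq2$, and let $\nu_r$ be its dilate by $r$. The theorems of Stein and Bourgain \cite{St,B2,MSS} state that $\varphi\mapsto\sup_{r>0}|\varphi*\nu_r|$ is bounded on $L^4(E)$. They also give $\alpha>0$ such that
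\[\Bigl\|\sup_{1\leq r\leq2}|\varphi*\nu_r|\Bigr\|_4\ll\Lambda^{-\alpha}\|\varphi\|_4\]
when $\widehat\varphi$ is supported where $|\xi|\sim\Lambda\geq1$.

Both bounds pass to $\R^d$ by Fubini's theorem, and then to $X_i$ by transference. Rescale the second one and sum it over dyadic ranges of radii $r\geq a$ and frequencies $|\xi|\geq1/R$. For Borel $\varphi$ on $X_i$ and $R\leq a$ we obtain
\begin{equation}\label{max}
\Bigl\|\sup_{r>0}|\varphi*\nu_r|\Bigr\|_4\ll\|\varphi\|_4,\qquad
\Bigl\|\sup_{r\geq a}|(\varphi-\varphi*\psi^E_R)*\nu_r|\Bigr\|_4\ll\Bigl(\frac Ra\Bigr)^{\alpha}\|\varphi\|_4.
\end{equation}

\subsection{Box norms along random directions}

Let $u_1,\dots,u_s$ be independent random variables, and let $u_l^0,u_l^1$ be independent copies of them. Suppose that $\Phi$ is real, $|b_l|\leq1$, and $b_l$ does not depend on $u_l$. Then $s$ applications of Cauchy--Schwarz give
\begin{equation}\label{box}
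|\E\,\Phi\,b_1\cdots b_s|^{2^s}\leq\E\prod_{\omega\in\{0,1\}^s}\Phi(u_1^{\omega_1},\dots,u_s^{\omega_s}).
\end{equation}

Let $\bW=(W_1,\dots,W_s)$ be a random tuple of positive semidefinite $d\times d$ matrices, independent of the $z_l$. Put $h_l=LW_l^{1/2}z_l$, and let $\gamma_W$ be the centered Gaussian measure with covariance $W$. Define
\begin{equation}\label{boxdef}
[f]_{\bW;L}=\E\int\Delta_{h_1}\cdots\Delta_{h_s}f=\E\bigl\|(\Delta_{h_1}\cdots\Delta_{h_{s-1}}f)*\gamma_{L^2W_s/2}\bigr\|_2^2.
\end{equation}
This is symmetric in the $W_l$. By the last expression it is non-negative, even for fixed $\bW$, and it decreases when any $W_l$ increases. In particular $[f]_\bW=\lim_{L\to\infty}[f]_{\bW;L}$ exists for every limit function, and it is unchanged when some $W_l$ is multiplied by a positive constant. Writing $I^k$ for $k$ copies of the identity matrix, $f$ is uniform if and only if $[f]_{I^k}=0$ for all $k$.

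The next lemma is a concatenation theorem in the sense of Tao and Ziegler \cite{TZ}. Its proof adapts an argument of Kravitz, Kuca and Leng \cite{KKL}.

\begin{lem}\label{concat}
Let $w_1,\dots,w_s\in\R^d$ be non-zero, let $U$ have law $\mu$, and let $W_l=Uw_l\otimes Uw_l$. Then $[f]_\bW=0$ for every uniform $f$.
\end{lem}

\begin{proof}
Assume $|f|\leq1$. Let $(W,\bV)$ be a random tuple, with $\bV$ of length $r\geq0$. Let $(W',\bV')$ be an independent copy, and let the tuple $\bZ$ be independent of both. We claim that
\begin{equation}\label{step}
[f]_{W,\bV,\bZ}^2\leq[f]_{W+W',\bV,\bV',\bZ}^{4^{-r}}.
\end{equation}

Let $|\varphi|\leq1$ on $X_i$, and let $h,k_1,\dots,k_r$ be the increments belonging to $(W,\bV)$ at scale $L$. Then
\[[\varphi]_{W,\bV;L}=\int\varphi(x)\,\E\bigl(\varphi(x+h)\mathcal D(x)\bigr)dx,\qquad\mathcal D(x)=\prod_{0\neq\omega\in\{0,1\}^r}\Delta_h\varphi(x+\omega\cdot k).\]
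By Cauchy--Schwarz in $x$, the square of this is at most $\E\int\varphi(x+h)\varphi(x+h')\mathcal D\mathcal D'\,dx$. Let $L'\leq L$, and let $u_l,u_l'$ be further Gaussians with covariances $L'^2V_l/2$ and $L'^2V_l'/2$. Translate $x$ by $\sum_l(u_l+u_l')$, and replace $k_l,k_l'$ by $k_l-u_l$, $k_l'-u_l'$. The replacement changes the joint law by $O(L'/L)$ in total variation. Each factor of $\mathcal D\mathcal D'$ is now independent of one of the $2r$ new variables. Applying \eqref{box} in these variables, and then Jensen's inequality and monotonicity, we get
\[[\varphi]_{W,\bV;L}^2\leq[\varphi]_{W+W',\bV,\bV';L'}^{4^{-r}}+O(L'/L).\]
When $r=0$ only monotonicity is needed. Take $\varphi$ to be $f^i$ differenced by the increments of $\bZ$, and average over these, using Jensen's inequality and monotonicity again. Taking limits in $i$, $L$ and $L'$, in this order, proves \eqref{step}.

We now find $k(s)$ such that $[f]_{I^{k(s)},\bZ}=0$ implies $[f]_{\bW,\bZ}=0$, whenever $\bW$ is as in the lemma and $\bZ$ is independent of it. The lemma is the case of empty $\bZ$. We use induction, with $k(0)=0$. Write $\bW=(W,\bV)$, let $q\geq d$ be a power of $2$, and take independent copies $(W^1,\bV^1),\dots,(W^q,\bV^q)$. By iterating \eqref{step}, it suffices to have
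\[[f]_{W^1+\dots+W^q,\bV^1,\dots,\bV^q,\bZ}=0.\]
The sum is almost surely positive definite, so it exceeds $\VE I$ with probability tending to $1$ as $\VE\to0$. By monotonicity it therefore suffices to have $[f]_{I,\bV^1,\dots,\bV^q,\bZ}=0$. Each $\bV^l$ is now independent of the other entries, and the induction hypothesis lets us replace it by $I^{k(s-1)}$. So $k(s)=1+qk(s-1)$ works.
\end{proof}

\section{Proof of Proposition \ref{P1}}\label{proof1}

We need the inverse theorem of Green, Tao and Ziegler in the following form. Here $\|\varphi\|_{U^k}^{2^k}=\int\Delta_{h_1}\cdots\Delta_{h_k}\varphi(y)\,dy\,dh$, with Lebesgue measure in all variables.

\begin{lem}\label{inverse}
Let $k\geq2$ and $\VE>0$. There are a nilmanifold $G/\Gamma$, a continuous $F:G/\Gamma\to\R$ that has a zero, and constants $D,c>0$, with the following property. If $\varphi:\R^d\to[-1,1]$ is supported in $[0,1]^d$ and $\|\varphi\|_{U^k}\geq\VE$, then $\int\varphi(y)F(g(y)\Gamma)\,dy\geq c$ for some polynomial $g:\R^d\to G$ of degree at most $D$.
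\end{lem}

The structured functions form an algebra that is closed under composition with continuous functions. Their closure in $L^2(X)$ is therefore $L^2(\mathcal Z)$ for a $\sigma$-algebra $\mathcal Z$. As in Szegedy's approach \cite{Sz}, we let $f_{\rm str}$ represent $\E(f|\mathcal Z)$. Translation by any sequence $(y_i)$ preserves the measure and the structured functions, so it commutes with this projection. Hence continuity of $f$ passes to both parts.

It remains to show that a limit function $f$ with $|f|\leq1$ which is not uniform correlates with a structured function. Since $[f]_{1;L}^2\leq[f]_{2;L}$, there are $k\geq2$ and $\VE>0$ with $[f]_{k;L}>\VE$ for all $L$. So there are $L_i\leq N_i$ with $\lim_iL_i=\infty$ and $[f^i]_{k;L_i}>\VE$ for most $i$. By monotonicity we may decrease $L_i$, by a factor of at most $2$, so that $N_i/L_i$ is an integer.

Put $\varphi_x(y)=f^i(x+L_iy)1_{[0,1]^d}(y)$, and let $\gamma$ be the standard Gaussian density. Then
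\[[f^i]_{k;L_i}=\int_{X_i}\iint\varphi_x(y)\prod_{\omega\neq0}f^i\bigl(x+L_i(y+\omega\cdot h)\bigr)\prod_{l=1}^k\gamma(h_l)\,dy\,dh\,dx.\]
At a cost of $\VE/2$, restrict each factor with $\omega\neq0$ to $|y+\omega\cdot h|\leq K$, where $K=K(\VE,k)$. Expand $\gamma(h_l)$ in the exponentials $e(\xi\cdot(y+h_l))e(-\xi\cdot y)$. The $U^k$ norm is invariant under modulation, so the Gowers--Cauchy--Schwarz inequality gives $\int\|\varphi_x\|_{U^k}dx\geq2\VE'$, with $\VE'>0$ independent of $i$.

By averaging, $X_i$ has a partition into cubes $x+L_i[0,1)^d$ of which a proportion at least $\VE'$ satisfy $\|\varphi_x\|_{U^k}\geq\VE'$. On each of these put $\pi^i(x+L_iy)=g(y)\Gamma$, with $g$ supplied by Lemma \ref{inverse}. On the other cubes let $\pi^i$ be constant, equal to a zero of $F$. For almost every point of $X$, the distance from $x_i$ to the boundary of its cube tends to infinity. So $\pi$ is locally polynomial, and $\int f\cdot F\circ\pi\geq c\VE'$.\qed

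\subsection{Proof of Lemma \ref{inverse}}

The theorem of \cite{GTZ} says that a $1$-bounded function on $\{1,\dots,N\}$ with normalized $U^k$ norm at least $\VE$ has correlation at least $c(k,\VE)$ with a sequence $F_0(g_1^{\,m}g_0\Gamma_0)$. Here $g_0,g_1\in G_0$, the nilmanifold $G_0/\Gamma_0$ comes from a finite list, and $F_0$ has bounded Lipschitz norm. The list and the bound depend only on $k$ and $\VE$. By the Arzel\`a--Ascoli theorem we may take $F_0$ from a finite list too. For a real function we may take $F_0$ real and the correlation positive.

By approximation in $L^1$ we may assume that $\varphi$ is continuous. Let $J$ be large in terms of $\varphi$. The linear form $\iota(m)=\sum_lm_l(2J)^{l-1}$ is a Freiman isomorphism from $\{0,\dots,J-1\}^d$ onto a subset of $[0,(2J)^d)$. By Riemann sums, the function $\iota(m)\mapsto\varphi(m/J)$, extended by zero, has normalized $U^k$ norm $\gg\VE$. Therefore
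\begin{equation}\label{discrete}
J^{-d}\sum_m\varphi(m/J)F_0(p_0(m)\Gamma_0)\geq c',\qquad p_0(t)=g_1^{\iota(t)}g_0,
\end{equation}
where $c'>0$ depends only on $d,k,\VE$.

We interpolate by the suspension used in \cite[Appendix C]{GTZ}. Form $\mathfrak p_1$ from $G_0$, and let $G=\exp\mathfrak p_1\rtimes\R^d$, with product $(p,u)(p',u')=(p\,p'(\cdot+u),u+u')$. This is a connected, simply connected nilpotent group, and $\Gamma=\{p:p(\Z^d)\subseteq\Gamma_0\}\rtimes\Z^d$ is a lattice in it. Take $\vartheta\in C_c((0,1)^d)$ with integral $1$, and put
\[F((p,u)\Gamma)=\sum_{m\in\Z^d}\vartheta(u-m)F_0(p(m-u)\Gamma_0).\]
This is well defined and continuous, and it vanishes where $u=0$. The map $g(y)=(1,Jy)(p_0,0)$ is polynomial of degree at most the step of $G$, and
\[F(g(y)\Gamma)=\sum_m\vartheta(Jy-m)F_0(p_0(m)\Gamma_0).\]
So \eqref{discrete} gives $\int\varphi F(g\Gamma)\geq c'/2$. Finally, take the product of the finitely many possible $G/\Gamma$ and the sum of the corresponding $F$. In each unused factor let $g$ be constant at a zero of that summand.\qed

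\section{Proof of Proposition \ref{P2}}\label{proof2}

We may assume that $f_1$ is uniform and that $|f_j|\leq1$ for all $j$.

\subsection{Case (a)}

Identify the span of $P$ with $\R^m$, so that $2\leq m\leq n<d$. For a subspace $E\subseteq\R^d$ with $\dim E\geq m$ and a positive semidefinite $m\times m$ matrix $S$, let $\sigma_{E,S}$ be the $O(E)$-invariant probability measure on the linear maps $M:\R^m\to E$ with $M^TM=S$. Since $m<d$,
\[\A_\lm(x)=\int\prod_jf_j(x+Mv_j)\,d\sigma_{\R^d,\lm^2I}(M).\]
The following inequality removes a function at the cost of one dimension, and it does not move $x$.

\begin{lem}\label{vdc}
Let $\dim E\geq m+1$, $S\geq L^2I$, and let $\xi\in\R^m$ be a unit vector. Let $b$ and $\Phi$ be real and bounded by $1$, and suppose that $b(M)$ depends only on the restriction of $M$ to $\xi^\perp$. Then
\[\Bigl|\int b\,\Phi\,d\sigma_{E,S}\Bigr|^2\leq4\,\E\Bigl|\int\Phi(M+tu\otimes\xi)\,\Phi(M-tu\otimes\xi)\,d\sigma_{E\cap u^\perp,\,S-t^2\xi\otimes\xi}(M)\Bigr|,\]
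where $t$ is uniform in $[0,L]$ and $u$ is an independent uniform unit vector in $E$.
\end{lem}

Put $s=n-m+1$. There are unit vectors $\xi_1,\dots,\xi_s\in\R^m$ with $c_l:=\xi_l\cdot v_1\neq0$, such that each of $v_2,\dots,v_n$ is orthogonal to some $\xi_l$. Indeed, choose $m-1$ of the $v_j$ that form a basis together with $v_1$, and take $\xi_1$ orthogonal to them. Use one further $\xi_l$ for each of the other $n-m$ vectors, which is possible because $P$ is admissible.

Let $\lm\geq2dL$, and apply Lemma \ref{vdc} with $\xi_1,\dots,\xi_s$ in turn. At step $l$, the function $b$ consists of all surviving factors $f_j$ with $\xi_l\cdot v_j=0$. The hypotheses hold, since $\dim E=d-l+1\geq m+1$ and $S\geq(\lm^2-sL^2)I\geq\lm^2I/4$. In the end only $f_1$ survives. The unit vectors produced are distributed like $Ue_1,\dots,Ue_s$, where $U$ has law $\mu$. We obtain the pointwise bound
\begin{equation}\label{pointwise}
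|\A_\lm(x)|^{2^s}\ll\E\,\bigl|\varphi_{t,U}*\sigma^{E_U}_r(x)\bigr|,\qquad\varphi_{t,U}(y)=\prod_{\pm}f_1\Bigl(y+\sum_{l=1}^s\pm c_lt_lUe_l\Bigr).
\end{equation}
Here $t$ is uniform in $[0,L]^s$, and $\sigma_r^{E_U}$ is normalized measure on the sphere of radius $r$ in $E_U=\operatorname{span}(Ue_{s+1},\dots,Ue_d)$, where
\[r^2=\lm^2|v_1|^2-\sum_lc_l^2t_l^2\geq\lm^2|v_1|^2/4.\]

The scale $\lm$ now appears only in the radius of a linear spherical average, and $\dim E_U=d-s\geq m\geq2$. Let $R\geq L$, and let $a$ be large in terms of $R$. By \eqref{max},
\[\Bigl\|\sup_{\lm\geq a}|\A_\lm|\Bigr\|_1^{2^s}\ll\E\|\varphi_{t,U}*\psi_R^{E_U}\|_2^{1/2}+(R/a)^\alpha.\]
Put $W_l=Ue_l\otimes Ue_l$ and $\bW_s=(W_1,\dots,W_{s+1})$. Since $Ue_{s+1}\in E_U$,
\[\|\varphi_{t,U}*\psi_R^{E_U}\|_2\ll\|\varphi_{t,U}*\gamma_{L^2W_{s+1}/2}\|_2+L/R.\]
The function $\varphi_{t,U}$ is a translate of $\Delta_{h_1}\cdots\Delta_{h_s}f_1$ with $h_l=2c_lt_lUe_l$. The law of $2c_lt_l$ is at most a constant multiple of the Gaussian law of variance $L^2$. By \eqref{boxdef} we conclude that, on each $X_i$,
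\begin{equation}\label{control}
\Bigl\|\sup_{\lm\geq a}|\A_\lm|\Bigr\|_1^{2^s}\ll[f_1]_{\bW_s;L}^{1/4}+(L/R)^{1/2}+(R/a)^\alpha.
\end{equation}
The constant depends only on $d$, $|v_1|$ and a lower bound for the $|c_l|$. Take limits in $i$, $a$, $R$ and $L$, in this order, and apply Lemma \ref{concat}.\qed

\subsection{Case (b)}

Let $\rho_\theta$ be rotation by $\theta$ in the plane orthogonal to $v_3,\dots,v_n$. Replace $U$ by $U\rho_\theta$, average over $\theta$, and apply Cauchy--Schwarz in $U$. This gives
\[|\A_\lm(x)|^2\leq\frac1{2\pi}\int_0^{2\pi}\A^\theta_\lm(f_1,f_2,f_1,f_2)(x)\,d\theta,\]
where $\A^\theta$ belongs to the configuration $\{0,v_1,v_2,\rho_\theta v_1,\rho_\theta v_2\}$. The projections of $v_1$ and $v_2$ to the plane are linearly independent, so this configuration is admissible for all but finitely many $\theta$. It has $5\leq d$ points, so \eqref{control} applies to it with some $s\leq3$.

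Choose the $\xi_l$ measurably in $\theta$. Outside a set of $\theta$ of measure $\VE$, the $|c_l|$ are bounded below and \eqref{control} holds uniformly. Taking limits as before gives $\|\A\|_*^2\leq\VE$ for every $\VE>0$.\qed

\subsection{Case (c)}

Suppose first that the $f_j$ are Lipschitz. Since $d\geq3$ and $P$ is admissible, for $2\leq j\leq n$ there is a skew-symmetric matrix $\Theta_j$ with $\Theta_jv_j=0$ and $w_j:=\Theta_jv_1\neq0$. Replace $U$ by $U\exp(\lm^{-1}\sum_lt_l\Theta_l)$, where the $t_l$ are independent centered Gaussians of variance $L^2/2$. Then
\[\A_\lm(x)=\int\E\prod_jf_j\Bigl(x+\lm Uv_j+\sum_lt_lU\Theta_lv_j\Bigr)d\mu(U)+O(L^2/\lm).\]
For $j\geq2$ the $j$th factor does not depend on $t_j$. So \eqref{box} gives
\begin{equation}\label{lin}
|\A_\lm(x)|^{2^{n-1}}\leq\int\varphi_U(x+\lm Uv_1)\,d\mu(U)+O(L^2/\lm),
\end{equation}
where $\varphi_U(y)=\E\prod_\omega f_1(y+\sum_lt_l^{\omega_l}Uw_l)\geq0$.

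For a limit function $\varphi\geq0$ and a smooth $\vartheta\geq0$ on $SO(d)$, we claim that
\begin{equation}\label{cap}
\Bigl\|\int\vartheta(U)\varphi(\cdot+\lm Uv_1)\,d\mu(U)\Bigr\|_*\leq\int\vartheta\,d\mu\int\varphi.
\end{equation}
Write $\varphi=(\varphi-\varphi*\psi_R)+(\varphi*\psi_R-\bar\varphi)+\bar\varphi$. By \eqref{max}, the first term contributes nothing, and the contribution of the second tends to $0$ as $R\to\infty$. For fixed $a$ and $b$, \eqref{meanprop} and \eqref{max} let us replace the third term by $\bar\varphi*\psi_{R'}$. This function varies by $O(b/R')$ over distances $O(b)$. Letting $R'\to\infty$ proves \eqref{cap}.

For fixed $L$, the function $\varphi_U(y)$ is Lipschitz in $U$, uniformly in $y$ and $i$. It is thus a uniform limit of finite sums $\sum_l\vartheta_l(U)\varphi_{U_l}(y)$, with $(\vartheta_l)$ a smooth partition of unity. From \eqref{lin} and \eqref{cap} we obtain
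\[\|\A(f_1,\dots,f_n)\|_*^{2^{n-1}}\leq[f_1]_{\bW;L},\qquad\bW=(Uw_j\otimes Uw_j)_{2\leq j\leq n}.\]
Both sides are $L^2$-continuous on $1$-bounded functions, the left one by \eqref{stein}. By mollification, the inequality extends to continuous $f_j$. Now let $L\to\infty$ and apply Lemma \ref{concat}.\qed

\subsection{Proof of Lemma \ref{vdc}}

Let $w$ be the vector with $\xi\cdot w=1$ that is $S$-orthogonal to $\xi^\perp$. Then $|w|\geq1$, so $\rho:=(w\cdot Sw)^{1/2}\geq L$. Write $M=M'+z\otimes\xi$ with $z=Mw$. The map $M'=M(I-w\otimes\xi)$ carries the same information as $M|_{\xi^\perp}$. Given $M'$, the vector $z$ is uniform on the sphere of radius $\rho$ in the orthogonal complement of $M(\xi^\perp)$ in $E$. This complement has dimension at least $2$. We may therefore generate $z$ by choosing a random great circle $\theta\mapsto z(\theta)$ and then a uniform $\theta$.

Shift $\theta$ by an independent $\theta'$, uniform in $[0,2L/\rho]$. This leaves $b$ unchanged. Cauchy--Schwarz in all variables except $\theta'$, followed by a recentering of $\theta$, gives
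\[\Bigl|\int b\,\Phi\,d\sigma_{E,S}\Bigr|^2\leq\E\,\Phi(M'+z(\theta+\beta)\otimes\xi)\,\Phi(M'+z(\theta-\beta)\otimes\xi).\]
Here $\beta=|\theta'-\theta''|/2$ lies in $[0,L/\rho]$ and has density at most $2\rho/L$. The two arguments equal $M_0\pm tu\otimes\xi$, where
\[M_0=M'+\cos\beta\,z(\theta)\otimes\xi,\qquad t=\rho\sin\beta,\qquad u=z'(\theta)/\rho.\]
The variable $t$ lies in $[0,L]$ and has density at most $2/(L\cos1)\leq4/L$. The unit vector $u$ is orthogonal to the range of $M_0$, so $M_0^TM_0=S-t^2\xi\otimes\xi$.

For given $t$, the pairs $(u,M_0)$ with these properties form a single orbit of $O(E)$, and their law is invariant. Hence $u$ is uniform and, given $u$, the map $M_0$ has law $\sigma_{E\cap u^\perp,S-t^2\xi\otimes\xi}$. The lemma follows.\qed

\section{Proof of Proposition \ref{P3}}\label{proof3}

We use two lemmas about polynomial orbits with arbitrary coefficients. They are proved in Section \ref{nil}. The first is related to the theorems on dilated curves in \cite{BF,KSS}, and the second is a simple form of the factorization in \cite{GT}. Throughout, $\Sigma$ denotes a space $[0,1]^p\times SO(d)^q$ with its natural probability measure. A polynomial on $\Sigma$ is a polynomial in the coordinates and the matrix entries. A \emph{cone} is a subset of a Euclidean space that is closed under multiplication by non-negative scalars.

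\begin{lem}[Equidistribution]\label{equi}
Fix $\Sigma$, a nilmanifold $H/\Lambda$, $F\in C(H/\Lambda)$, $D$ and $\VE>0$. There are $K$ and finitely many characters of $H$ with the following property. If $\Psi:\Sigma\to H$ is polynomial of degree at most $D$, and $\osc(\chi\circ\Psi)\geq K$ for each of these characters $\chi$, then
\[\Bigl|\int_\Sigma F(\Psi\Lambda)-\int_{H/\Lambda}F\Bigr|\leq\VE.\]
\end{lem}

\begin{lem}[Factorization]\label{factor}
Let $G/\Gamma$ be a nilmanifold and $\Omega$ a cone. Let $\mathcal V$ be a finite-dimensional Lie algebra of polynomial maps $\Omega\to\mathfrak g$ that contains the constants, and let $\Phi_i\in\exp\mathcal V$. There are a rational subgroup $H$, an element $\beta\in G$, and $\beta_i,\Psi_i\in\exp\mathcal V$ such that
\[\Phi_i\Gamma=\beta_i\Psi_i\Gamma,\qquad\lim_i\beta_i\equiv\beta,\qquad\Psi_i(0)=1,\qquad\Psi_i(\Omega)\subseteq H,\]
and such that there is no character $\chi$ of $H$ with $\lim_i\chi\circ\Psi_i=0$.
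\end{lem}

These limits are taken in finite-dimensional spaces, so they are locally uniform.

For $S\subseteq(\R^d)^n$, a \emph{relation of $S$} is a tuple of real polynomials $Q_0,\dots,Q_n$ on $\R^d$ such that
\[Q_0(y)+\sum_{j=1}^nQ_j(y+z_j)=0\qquad(y\in\R^d,\ z\in S).\]
Write $Uv=(Uv_1,\dots,Uv_n)$ and $S_t=\{tUv:U\in SO(d)\}$, and let $\mathcal C_P=\bigcup_{t\geq0}S_t$. Sphericity enters only through the next lemma.

\begin{lem}\label{relations}
If $P$ is spherical, then $S_1$ and $\mathcal C_P$ have the same relations. If $P$ is a simplex, then every relation of $S_1$ consists of constants.
\end{lem}

Call a polynomial map $z$ from some $\Sigma$ to a cone $\mathcal C\subseteq(\R^d)^n$ \emph{full} if $z(\Sigma)$ and $\mathcal C$ have the same relations. Fix a locally polynomial $\pi$ through which all the $f_j$ factor. For a continuous $F:(G/\Gamma)^n\to\mathbb C$ put
\[\B^z_\lm F(x)=\int_\Sigma F\bigl(\pi(x+\lm z_1),\dots,\pi(x+\lm z_n)\bigr).\]
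Thus $\A_\lm=\B_\lm^zF$ for $z(U)=Uv$ and a product function $F$.

\begin{lem}\label{compare}
If $z$ and $z'$ are full in the same cone, then $\|\B^z_\lm F-\B^{z'}_\lm F\|_2\to0$ as $\lm\to\infty$, for every continuous $F$.
\end{lem}

We deduce the proposition in three steps.

\smallskip
\emph{Step 1: windows.} Fix $x\in X$ for which \eqref{local} holds. Apply Lemma \ref{factor} in $G^n/\Gamma^n$ with $\Omega=\mathcal C_P$ and $\Phi_i(z)=(g_i(z_j))_j$. For $\mathcal V$ take the maps $(Y_j(z_j))_j$ with $Y_j\in\mathfrak p_D$. For a character $\chi$ of $H$, write
\[\chi\circ\Psi_i(\lm Uv)=q_i(\lm)+r_i(\lm,U),\qquad\int r_i(\lm,U)\,d\mu(U)=0.\]
Both terms are polynomials of bounded degree that vanish at $\lm=0$. Also $q_i$ has no linear term, since $\int U\,d\mu=0$. Call $\chi$ \emph{radial} if $\lim_ir_i=0$. Fix norms on these spaces of polynomials, and let $K$ be given.

If $\chi$ is not radial, then $\lim_i\|r_i\|\in(0,\infty]$, and $r_i/\|r_i\|$ has a non-zero limit $r$. Since $r$ has mean zero in $U$ and vanishes at $\lm=0$, we have $\osc_Ur(\lm,U)\to\infty$ as $\lm\to\infty$. Hence for all large $a$, every $b$ and most $i$,
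\[\osc_Ur_i(\lm,U)\geq K\qquad\text{for all }\lm\in[a,b].\]

If $\chi$ is radial, then $\lim_i\|q_i\|\in(0,\infty]$, and $q_i/\|q_i\|$ has a limit of degree at least $2$. So there is $c>0$ such that for all large $a$, every $b$ and most $i$, we have $|q_i'(t)|\geq ct$ on $[a,b]$. On an interval $[\lm,\lm+\tau]\subseteq[a,b]$ with $\lm\tau\geq a$, the oscillation of $q_i$ is then at least $ca$. This exceeds $K$ when $a$ is large.

In both cases $\chi\circ\Psi_i((\lm+t\tau)Uv)$ has oscillation at least $K$ over $(t,U)\in[0,1]\times SO(d)$. Apply Lemma \ref{equi} to the function $h\mapsto F(\beta h\Gamma^n)$ on $H/(H\cap\Gamma^n)$, and recall that $\beta_i\to\beta$. For all large $a$, every $b$ and most $i$, all the window averages $\A_I(x_i)$ lie within $2\VE$ of the integral of this function. Thus $\lim_a\lim_b\OO_{a,b}(x)=0$ for almost every $x$. Dominated convergence gives convergence along windows.

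\smallskip
\emph{Step 2: spherical configurations.} The condition $\lm\tau\geq a$ was needed only for radial characters. We show that there are none, for almost every $x$.

By Lemma \ref{relations}, the maps $z(U)=Uv$ and $z'(t,U)=(1+t)Uv$ are full in $\mathcal C_P$. Apply Lemma \ref{compare} and Fatou's lemma to a countable uniformly dense set of functions. For almost every $x$ we get
\begin{equation}\label{fatou}
\liminf_{\lm\to\infty}|\B^z_\lm F'(x)-\B^{z'}_\lm F'(x)|=0\qquad\text{for every continuous }F'.
\end{equation}
Suppose that $\chi$ is radial at such an $x$. The function $\beta h\Gamma^n\mapsto e(\chi(h))$ is well defined and continuous on the compact set $\beta H\Gamma^n/\Gamma^n$. Let $F'$ be a continuous extension of it. Then
\[\B^z_\lm F'(x)=\lim_ie(q_i(\lm)),\qquad\B^{z'}_\lm F'(x)=\lim_i\int_1^2e(q_i(t\lm))\,dt.\]
The first has modulus $1$. The second tends to $0$ as $\lm\to\infty$ by van der Corput's lemma, because $q_i(0)=0$ and $\lim_i\|q_i\|>0$. This contradicts \eqref{fatou}.

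\smallskip
\emph{Step 3: simplices.} By Lemma \ref{relations}, the map $z(U)=Uv$ is full in the cone $(\R^d)^n$. So is the inclusion $z'$ of $[0,1]^{dn}$. For the latter, $\B^{z'}_\lm F$ is the product of the averages of the $f_j$ over cubes of side $\lm$, which tends to $\bar f_1\cdots\bar f_n$. Lemma \ref{compare} shows that $\A_\lm$ has the same limit.\qed

\subsection{Proof of Lemma \ref{relations}}

Let $P$ lie on the sphere with center $o$ and radius $\rho$, and put $u_j=v_j-o$ for $0\leq j\leq n$. Replacing $y$ by $y-tUo$, we see that $(Q_j)$ is a relation of $S_t$ if and only if $\sum_{j=0}^nQ_j(y+tUu_j)$ vanishes for all $y$ and $U$.

The classical expansion of a plane wave in spherical harmonics reads
\[\exp(\xi\cdot u)=\sum_{\ell\geq0}J_\ell(|\xi|^2|u|^2)\,Z_\ell(\xi,u).\]
Here the zonal harmonic $Z_\ell$ is a homogeneous harmonic polynomial of degree $\ell$ in each variable, with $Z_0=1$ and $Z_1=\xi\cdot u$. Each $J_\ell$ is a power series with $J_\ell(0)\neq0$. Substitute $\xi=t\nabla$ and use Taylor's formula. Since all the $u_j$ have the same length, we obtain the finite sum
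\[\sum_{j=0}^nQ_j(y+tUu_j)=\sum_\ell t^\ell J_\ell(t^2\rho^2\nabla^2)R_\ell(y,U),\qquad R_\ell=\sum_{j=0}^nZ_\ell(\nabla,Uu_j)Q_j(y).\]

As a function of $U$, the $\ell$th term is a sum of matrix coefficients of the representation on spherical harmonics of degree $\ell$. These representations are irreducible and inequivalent, so the terms are orthogonal in $L^2(\mu)$. The operator $J_\ell(t^2\rho^2\nabla^2)$ is injective on polynomials, because $J_\ell(0)\neq0$. Hence, for $t>0$, the tuple $(Q_j)$ is a relation of $S_t$ if and only if every $R_\ell$ vanishes. This condition does not involve $t$, and the case $t=0$ follows by continuity.

The equations $R_0=R_1=0$ give $\sum_{j=1}^nUv_j\cdot\nabla Q_j(y)=0$. For $d\geq3$ the group $SO(d)$ spans all $d\times d$ matrices, so $U$ may be replaced by any matrix. If the $v_j$ are linearly independent, this forces $\nabla Q_j=0$ for $j\geq1$. Then $Q_0$ is constant too.\qed

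\subsection{Proof of Lemma \ref{compare}}

Let $\mathcal C$ be the cone. It suffices to show that $\langle\B^z_\lm F,\B^{z'}_\lm F\rangle$ has a limit which is the same for all full $z$ and $z'$. By translation invariance on $X_i$, this inner product is the integral over $x\in X$ of
\begin{equation}\label{inner}
\lim_i\int_{[0,1]^d}\B^z_\lm F(x_i+\lm y)\,\overline{\B^{z'}_\lm F(x_i+\lm y)}\,dy.
\end{equation}
Fix $x$ for which \eqref{local} holds. On the cone $\Omega=\R^d\times\mathcal C\times\mathcal C$, apply Lemma \ref{factor} to
\[\Phi_i(y,w,w')=\bigl(g_i(y+w_j),g_i(y+w'_j)\bigr)_j\in G^{2n}.\]
For $\mathcal V$ take the maps $(Y_j(y+w_j),Y_j'(y+w_j'))_j$ with $Y_j,Y_j'\in\mathfrak p_D$. The resulting $H$ and $\beta$ do not depend on $z$ and $z'$.

Let $\chi$ be a character of $H$, and extend its differential linearly to $\mathfrak g^{2n}$. Since $\log\Psi_i\in\mathcal V$, the function $\chi\circ\Psi_i=d\chi(\log\Psi_i)$ lies in the space $\mathcal Q$ of functions on $\Omega$ of the form
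\[p=\sum_jQ_j(y+w_j)+\sum_jQ'_j(y+w'_j),\qquad p(0)=0,\]
where the $Q_j,Q_j'$ are polynomials of bounded degree.

Suppose that $p\in\mathcal Q$ is constant on $\mathcal S=[0,1]^d\times z(\Sigma)\times z'(\Sigma')$. Then each of its two sums equals a polynomial in $y$ alone, first for $y\in[0,1]^d$ and hence for all $y$. Since $z$ and $z'$ are full, these identities hold on all of $\Omega$. So $p$ is constant on $\Omega$, and therefore zero. Thus the oscillation over $\mathcal S$ is a norm on $\mathcal Q$.

The space $\mathcal Q$ is finite-dimensional and is spanned by homogeneous functions of positive degree. It follows that $\osc_{\mathcal S}p(\lm\,\cdot)\gg\lm\osc_{\mathcal S}p$ for $\lm\geq1$. For every character $\chi$ we therefore have
\[\lim_i\osc_{\mathcal S}\chi\circ\Psi_i(\lm\,\cdot)\longrightarrow\infty\qquad\text{as }\lm\to\infty.\]
By Lemma \ref{equi}, the quantity \eqref{inner} tends to the integral of $(F\otimes\overline F)(\beta h\Gamma^{2n})$ over $H/(H\cap\Gamma^{2n})$. This does not depend on $z$ and $z'$, and dominated convergence completes the proof.\qed

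\section{Proof of Lemmas \ref{equi} and \ref{factor}}\label{nil}

\subsection{Proof of Lemma \ref{equi}}

There are countably many characters, so by a diagonal argument it suffices to prove the following statement.

\smallskip
\emph{Let $\Psi_k:\Sigma\to H$ be polynomial of bounded degree, with $\osc(\chi\circ\Psi_k)\to\infty$ for every character $\chi$. Then the law of $(\sigma,\Psi_k(\sigma)\Lambda)$ converges weakly to the product measure on $\Sigma\times H/\Lambda$.}

\smallskip
We use induction on $\dim H$, the case of the trivial group being clear. As in \cite{KSS}, we first show that limit measures are invariant under a flow. Let $\varrho$ be a subsequential limit, with fibers $\varrho_\sigma$. There are countably many non-trivial normal rational subgroups $N$. By induction, for almost every $\sigma$,
\begin{equation}\label{quot}
\varrho_\sigma\text{ projects to Haar measure on }H/N\Lambda\text{, for each such }N.
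\end{equation}

Consider the coordinate vector fields on the cube, together with a basis of left-invariant vector fields on each $SO(d)$. If $\partial$ is one of them, then $Y_k=(\partial\Psi_k)\Psi_k^{-1}$ is an $\mathfrak h$-valued polynomial of bounded degree, and $\partial(\chi\circ\Psi_k)=d\chi(Y_k)$. Since $H$ has a character and $\Sigma$ is connected, we can choose $\partial$ and a subsequence such that $w_k=\sup|Y_k|\to\infty$. We may also assume that $Y_k/w_k$ converges uniformly to a polynomial $Y\neq0$.

Let $\sigma_k$ be the result of moving $\sigma$ along $\partial$ for time $\tau/w_k$. This motion preserves measure in the interior of $\Sigma$. Locally uniformly there, we have $\sigma_k\to\sigma$ and $\Psi_k(\sigma_k)\Psi_k(\sigma)^{-1}\to\exp(\tau Y(\sigma))$. Hence, for almost every $\sigma$, the measure $\varrho_\sigma$ is invariant under $\exp(\R Y(\sigma))$, and $Y(\sigma)\neq0$. Fix such a $\sigma$ satisfying \eqref{quot}, and write $Y=Y(\sigma)$.

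Let $\mathfrak n$ be the smallest rational subalgebra containing $\Ad(H)Y$, and let $N=\exp\mathfrak n$. The algebra $\mathfrak n$ is invariant under $\Ad(\Lambda)$, and $\Lambda$ is Zariski dense, so $N$ is normal. Call $g\in H$ \emph{exceptional} if $\Ad(g^{-1})Y$ lies in a proper rational subalgebra of $\mathfrak n$. By the minimality of $\mathfrak n$, the exceptional points form a countable union of proper algebraic sets, which is Haar null. This union is invariant under right multiplication by $\Lambda$ and by the center of $H$. Applying \eqref{quot} to the center, we see that its image in $H/\Lambda$ is $\varrho_\sigma$-null.

If $g$ is not exceptional, then $\Ad(g^{-1})Y$ is annihilated by no character of $N$. By Green's theorem \cite{AGH}, it generates a uniquely ergodic flow on $N/(N\cap\Lambda)$. So the orbit $\exp(\tau Y)g\Lambda$ equidistributes in $gN\Lambda=Ng\Lambda$. The invariant measure $\varrho_\sigma$ is the average of these orbit distributions, and is therefore $N$-invariant. By \eqref{quot} it is Haar measure.\qed

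\subsection{Proof of Lemma \ref{factor}}

Write $\Phi_i(0)=\beta_i\gamma_i$, with $\gamma_i\in\Gamma$ and $\beta_i$ in a fixed compact set, and put $\Psi_i=\beta_i^{-1}\Phi_i\gamma_i^{-1}$. This gives the four displayed properties with $H=G$. Among all factorizations with these properties, choose one with $\dim H$ minimal.

Suppose that $\lim_i\chi\circ\Psi_i=0$ for a character $\chi$. Let $\mathcal V_H$ be the space of $Y\in\mathcal V$ with $Y(0)=0$ and $Y(\Omega)\subseteq\mathfrak h$. It contains $\log\Psi_i$. The linear map $Y\mapsto d\chi\circ Y$ on $\mathcal V_H$ has a linear right inverse on its image. So there are $Y_i\in\mathcal V_H$ with $d\chi\circ Y_i=\chi\circ\Psi_i$ and $\lim_iY_i=0$.

Replace $\beta_i$ by $\beta_i\exp(Y_i)$, and $\Psi_i$ by $\exp(-Y_i)\Psi_i$. The four properties now hold for $\ker\chi$, which is a rational subgroup of smaller dimension. This contradicts minimality.\qed

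\begin{thebibliography}{99}

\bibitem{AGH} L. Auslander, L. Green and F. Hahn, \emph{Flows on Homogeneous Spaces}, Princeton Univ. Press, 1963.

\bibitem{BF} M. Bj\"orklund and A. Fish, \emph{Equidistribution of dilations of polynomial curves in nilmanifolds}, Proc. Amer. Math. Soc. 137 (2009), 2111--2123.

\bibitem{B1} J. Bourgain, \emph{A Szemer\'edi type theorem for sets of positive density in $\R^k$}, Israel J. Math. 54 (1986), 307--316.

\bibitem{B2} J. Bourgain, \emph{Averages in the plane over convex curves and maximal operators}, J. Analyse Math. 47 (1986), 69--85.

\bibitem{CLM} B. Cook, N. Lyall and \'A. Magyar, \emph{Multilinear maximal operators associated to simplices}, arXiv:2006.15723.

\bibitem{CMP} B. Cook, \'A. Magyar and M. Pramanik, \emph{A Roth-type theorem for dense subsets of $\R^d$}, Bull. London Math. Soc. 49 (2017).

\bibitem{Cu} N. Cutland, \emph{Nonstandard measure theory and its applications}, Bull. London Math. Soc. 15 (1983).

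\bibitem{FK} H. Furstenberg and Y. Katznelson, \emph{An ergodic Szemer\'edi theorem for commuting transformations}, J. Analyse Math. 34 (1978).

\bibitem{FKW} H. Furstenberg, Y. Katznelson and B. Weiss, \emph{Ergodic theory and configurations in sets of positive density}, in Mathematics of Ramsey Theory, Springer, 1990.

\bibitem{Gr} R. L. Graham, \emph{Recent trends in Euclidean Ramsey theory}, Discrete Math. 136 (1994).

\bibitem{GT} B. Green and T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. 175 (2012).

\bibitem{GTZ} B. Green, T. Tao and T. Ziegler, \emph{An inverse theorem for the Gowers $U^{s+1}[N]$-norm}, Ann. of Math. 176 (2012).

\bibitem{HLM} L. Huckaba, N. Lyall and \'A. Magyar, \emph{Simplices and sets of positive upper density in $\R^d$}, Proc. Amer. Math. Soc. 145 (2017), 2335--2347.

\bibitem{IPP} A. Iosevich, E. A. Palsson and M.-Q. Pham, \emph{Asymmetric $L^p$-improving and maximal estimates for the triangle averaging operator}, arXiv:2610.42061.

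\bibitem{J} R. L. Jones, \emph{Ergodic averages on spheres}, J. Anal. Math. 61 (1993).

\bibitem{KSS} B. Kra, N. Shah and W. Sun, \emph{Equidistribution of dilated curves on nilmanifolds}, arXiv:1712.02907.

\bibitem{KKL} N. Kravitz, B. Kuca and J. Leng, \emph{Quantitative concatenation for polynomial box norms}, arXiv:2407.08636.

\bibitem{LM} N. Lyall and \'A. Magyar, \emph{Product of simplices and sets of positive upper density in $\R^d$}, arXiv:1605.04890.

\bibitem{LMNW} N. Lyall, \'A. Magyar, A. Newman and P. Woolfitt, \emph{Discrete maximal operators and pinned simplices}, arXiv:2301.11359.

\bibitem{LMP} N. Lyall, \'A. Magyar and H. Parshall, \emph{Spherical configurations over finite fields}, Amer. J. Math. 142 (2020).

\bibitem{MSS} G. Mockenhaupt, A. Seeger and C. D. Sogge, \emph{Wave front sets, local smoothing and Bourgain's circular maximal theorem}, Ann. of Math. 136 (1992).

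\bibitem{St} E. M. Stein, \emph{Harmonic Analysis}, Princeton Univ. Press, 1993, Chapter XI.

\bibitem{Sun} W. Sun, \emph{Spherical higher order Fourier analysis over finite fields IV: an application to the geometric Ramsey conjecture}, preprint, 2023.

\bibitem{Sz} B. Szegedy, \emph{On higher order Fourier analysis}, arXiv:1203.2260.

\bibitem{TZ} T. Tao and T. Ziegler, \emph{Concatenation theorems for anti-Gowers-uniform functions and Host--Kra characteristic factors}, Discrete Anal. (2016).

\bibitem{W} C. Wang, \emph{Pinned distances and density theorems in $\R^d$}, arXiv:2509.01152.

\bibitem{Z} T. Ziegler, \emph{Nilfactors of $\R^m$-actions and configurations in sets of positive upper density in $\R^m$}, J. Anal. Math. 99 (2006), 249--266.

\end{thebibliography}

\end{document}
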